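\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}

\title{The Price of Uncoordinated Steiner Forests:\\ Greedy is $\Theta(\log k\log\log k)$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online Steiner forest problem, $k$ pairs of vertices of a weighted graph arrive in an arbitrary order, and each pair has to be connected on arrival. The greedy algorithm buys a cheapest path for the new pair, treating all edges bought earlier as free. It describes the network formed by agents who each pay for their own connection and do not coordinate. In 1996 Awerbuch, Azar and Bartal proved that its competitive ratio is $O(\log^2 k)$ and conjectured that it is $O(\log k)$. We show that the ratio is $\Theta(\log k\log\log k)$. This improves the upper bound for all instances and disproves the conjecture.

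The upper bound resembles the dumbbell analysis that Gao and Zhou gave for spanners built in an arbitrary order. That analysis needs short dumbbells, whereas a cheap request may join two very distant vertices. We show that all requests, except for a set carrying at most half of the cost, can be replaced by short dumbbells. We then count these by packing balls against the optimal forest. As a consequence, we also determine the price of anarchy of ordered cost-sharing protocols in undirected networks.
\end{abstract}

\section{Introduction}

Let $G$ be a connected undirected graph with positive edge lengths. A \emph{request} is a pair of vertices, called its \emph{terminals}. A \emph{Steiner forest} for requests $(s_1,t_1),\dots,(s_k,t_k)$ is a set of edges that connects $s_i$ to $t_i$ for every $i$. We write $\OPT$ for the least total length of such a set. In the online problem the requests are revealed one at a time, each must be served at once, and edges cannot be returned. The \emph{competitive ratio} of an algorithm is the worst ratio of its cost to $\OPT$.

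In this paper we study what happens when every request belongs to a separate agent. An agent uses the existing network for free and pays for whatever is missing. It therefore builds the cheapest extension that connects its own terminals, and nothing else. This is the \emph{greedy algorithm}. Better guarantees are known for algorithms that also buy edges the current request does not need~\cite{BC}, but a selfish agent has no reason to buy those. The competitive ratio of the greedy algorithm thus measures how much is lost when a network grows without a planner.

Awerbuch, Azar and Bartal~\cite{AAB} showed that this ratio is $O(\log^2k)$. They conjectured that it is $O(\log k)$, which would match the lower bound for all online algorithms~\cite{IW}. Bamas, Drygala and Maggiori~\cite{BDM} obtained $O(\log k\log\log k)$ on a large class of instances. For general instances, the best bounds we know of have remained $\Omega(\log k)$ and $O(\log^2 k)$.

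\paragraph{Our contribution.}
We close this gap. The main results are the following.
\begin{itemize}
\item On every graph, for every order of the requests and every way of breaking ties, the greedy algorithm pays $O(\log k\log\log k)\cdot\OPT$ (Theorem~\ref{thm:upper}).
\item For every large $k$ there is an instance on which it pays $\Omega(\log k\log\log k)\cdot\OPT$ (Theorem~\ref{thm:lower}). In this instance there are no ties, each request is served by a single edge, and the payments never increase.
\item The worst-case price of anarchy of an ordered cost-sharing protocol in undirected networks is $\Theta(\log k\log\log k)$ (Corollary~\ref{cor:game}).
\end{itemize}

The upper bound resembles, and takes its dumbbell language from, the work of Gao and Zhou~\cite{GZ} on uncoordinated spanners. Their agents build an edge unless some earlier edge has both of its ends nearby. Thus every edge carries a \emph{dumbbell}, a pair of balls around its ends that no later edge can join. They count the edges, regardless of the order of construction, by mapping each one to a pair of discrete centers at its own scale and applying a packing lemma.

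Greedy requests exclude each other in a similar way, but two ingredients are missing. First, the balls of a spanner edge have radius proportional to the length of the edge. The balls of a request have radius proportional only to its \emph{payment}, which may be far smaller than the distance between its terminals. Our main new step removes this difficulty. A cheap request with distant terminals must travel a long way on edges that the algorithm has paid for. We place a sparse set of \emph{hubs} on the bought network, and replace the request by a short dumbbell from one of its terminals to a hub. The requests for which this fails are charged to the cost of the algorithm itself.

Second, a general graph has no Euclidean packing lemma. We measure a ball by the length of the optimal forest inside it, and we give each center a radius that depends on how fast this measure grows around it. The growth rates at different scales telescope, except that $O(\log\log k)$ consecutive scales overlap. The lower bound shows that this overlap is real: it places $\Theta(\log\log k)$ families of chords, of different scales, on one path, so that each family costs $\Omega(\log k)$ times the length of the path.

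\paragraph{Related work.}
Imase and Waxman~\cite{IW} proved that the greedy algorithm is $O(\log k)$-competitive when all requests share a terminal, and that no online algorithm does better. For arbitrary pairs, Westbrook and Yan~\cite{WY} gave the first bound for the greedy algorithm. The $O(\log^2k)$ bound of~\cite{AAB} groups the requests by payment, maps each group to a graph of large girth on a net, and loses a logarithm for each of $O(\log k)$ groups. The cycle form of our separation lemma is theirs, and it predates~\cite{GZ}. Berman and Coulston~\cite{BC} designed a different algorithm with ratio $O(\log k)$.

The closest earlier work is that of Bamas, Drygala and Maggiori~\cite{BDM}. They define the \emph{contraction} of a request as the distance between its terminals divided by its payment. They prove that the requests of contraction below $\alpha$ cost $O(\log k\,(\log\alpha+\log\log k))\cdot\OPT$ in total. For some restricted settings they also reduce large contraction to small contraction by splitting requests. We follow them in separating requests by contraction, and Section~\ref{sec:upper} is in effect a short proof, by another method, of a bound of their type. The reduction in Section~\ref{sec:dumbbells}, which works for all instances, and the lower bound are new to our knowledge. Our hard instance has contraction one, so it also shows that their $\log\log k$ term cannot be removed.

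Chen, Roughgarden and Valiant~\cite{CRV} related the greedy algorithm to cost-sharing protocols, and used graphs of large girth to obtain a logarithmic lower bound from a single scale. We also borrow two standard techniques. The telescoping of local growth rates is familiar from metric embeddings~\cite{FRT,KLMN}. Adding edges between distant vertices for as long as possible goes back to Erd\H{o}s and Sachs~\cite{ES}. Dumbbells originate in the well-separated pair decomposition~\cite{CK}; see~\cite{HRR} for a recent treatment in general metrics. None of our proofs relies on a cited result.

\paragraph{Organization.}
Section~\ref{sec:dumbbells} defines the construction and turns its requests into short dumbbells. Section~\ref{sec:upper} counts the dumbbells and proves the upper bound. Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:games} treats cost sharing, and a variant in which agents cannot reuse parts of earlier paths.

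\section{Uncoordinated forest construction and a greedy choice of dumbbells}\label{sec:dumbbells}

We regard every edge of $G$ as a segment of its given length, so that the shortest-path distance $d$ is also defined for points inside edges. The closed ball of radius $r$ around $x$ is $B_r(x)$. Logarithms are in base two. We assume $k\ge4$ and $\OPT>0$, and put $\ell=\lceil\log k\rceil\ge2$.

\paragraph{Uncoordinated forest construction.}
Let $F_i$ be the set of edges bought by the first $i$ agents, with $F_0=\emptyset$. Let $d_i$ be the shortest-path distance when the edges of $F_{i-1}$ have length zero. Agent $i$ acts as follows.

\emph{Choose any path from $s_i$ to $t_i$ that is shortest when the edges of $F_{i-1}$ have length zero. Buy its missing edges, and pay $c_i=d_i(s_i,t_i)$.}

The total cost $\ALG=\sum_i c_i$ is the length of $F_k$. Note that $d_i\le d$, and so $c_i\le d(s_i,t_i)\le\OPT$. For $j=1,\dots,\ell$, the \emph{class} $I_j$ is defined by
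\[
D_j=\OPT/2^j,\qquad I_j=\{\,i: D_j<c_i\le 2D_j\,\}.
\]
A request in no class pays at most $\OPT/k$, so these requests together pay at most $\OPT$.

From now until Theorem~\ref{thm:upper} we fix $j$ and write
\[
D=D_j,\qquad L=16\ell D.
\]
Let $X$ be the set of terminals of the requests in $I_j$.

\begin{definition}[Short dumbbell]\label{def:dumbbell}
A \emph{short dumbbell} for a request $i\in I_j$ is an unordered pair of points $x,y\in X$ such that
\begin{enumerate}
\item $d(x,y)\le L$;
\item $d_i(x,y)>D/2$;
\item $x$ and $y$ are connected in $F_i$.
\end{enumerate}
\end{definition}

The points $x,y$ need not be the terminals of request $i$. Whatever the order of the requests, short dumbbells satisfy the following invariant. The case $q=2$ says that two dumbbells cannot be close at both ends, and is the analogue of the invariant in~\cite{GZ}.

\begin{lemma}[Separation]\label{lem:sep}
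Let $x_1y_1,\dots,x_qy_q$ be short dumbbells for $q\ge1$ distinct requests in $I_j$, and put $x_{q+1}=x_1$. Then $\sum_{a=1}^q d(y_a,x_{a+1})>D/2$.
\end{lemma}
\begin{proof}
Rotate the indices so that $x_1y_1$ belongs to the latest of these requests, say request $i$. For $a\ge2$ the points $x_a,y_a$ are connected in $F_{i-1}$, so $d_i(x_a,y_a)=0$. Going around the cycle from $y_1$ to $x_1$ gives
$D/2<d_i(y_1,x_1)\le\sum_{a=1}^q d(y_a,x_{a+1})$.
\end{proof}

\paragraph{A greedy choice of hubs.}
If $i\in I_j$ and $d(s_i,t_i)\le L$, then $s_it_i$ is itself a short dumbbell for $i$. Call the other requests of $I_j$ \emph{long}. Let $d_{F_i}$ denote the distance along the edges of $F_i$, with their original lengths. It is infinite between different components. For the purpose of the analysis, we select a set of \emph{hubs}, initially empty.
\begin{enumerate}
\item Go through the long requests $i\in I_j$ in order of arrival.
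\item For $x=s_i$ and then for $x=t_i$, check whether some existing hub $h$ has $d_{F_i}(x,h)\le L$.
\item If there is none, make $x$ a hub.
\end{enumerate}
Every hub belongs to $X$.

\begin{lemma}\label{lem:hubs}
The number $H$ of hubs is at most $2\,\ALG/L$.
\end{lemma}
\begin{proof}
If hub $h$ is created at request $i$, let $Z_h$ be the set of points of $F_i$ within $d_{F_i}$-distance $L/2$ of $h$. In $F_i$ there is a path from $h$ to the other terminal of request $i$. Its length exceeds $L$, because the request is long. So $Z_h$ has total length at least $L/2$.

Suppose that $h'$ is created after $h$, at request $i'\ge i$, and that $Z_h$ meets $Z_{h'}$. Since $F_i\subseteq F_{i'}$, we get $d_{F_{i'}}(h,h')\le L$, and $h'$ would not have become a hub. The sets $Z_h$ are therefore disjoint. They all lie in $F_k$, which has length $\ALG$.
\end{proof}

\begin{theorem}\label{thm:dumbbells}
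The requests in $I_j$ that have no short dumbbell pay at most $\ALG/(2\ell)$ in total.
\end{theorem}
\begin{proof}
Only long requests need attention. At most $H$ of them create a hub. Consider a long request $i$ that creates none. Then there are hubs $h,h'$, created by earlier requests and possibly equal, with
\[
d_{F_i}(s_i,h)\le L,\qquad d_{F_i}(t_i,h')\le L.
\]
In particular, $h,s_i,t_i,h'$ all lie in one component of $F_i$.

Suppose first that $h$ and $h'$ lie in different components of $F_{i-1}$. Then request $i$ decreases the number of components that contain a hub. This number starts at zero, increases by at most one when a hub is created, and never increases when edges are bought. So this case occurs at most $H$ times.

Otherwise $d_i(h,h')=0$, and
\[
D<c_i=d_i(s_i,t_i)\le d_i(s_i,h)+d_i(h',t_i).
\]
By symmetry we may assume that $d_i(s_i,h)>D/2$. We also have $d(s_i,h)\le d_{F_i}(s_i,h)\le L$, and $s_i,h$ are connected in $F_i$. Hence $s_ih$ is a short dumbbell for request $i$.

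Thus at most $2H$ requests of $I_j$ have no short dumbbell. Each pays at most $2D$. By Lemma~\ref{lem:hubs}, their total payment is at most $4DH\le 8D\cdot\ALG/L=\ALG/(2\ell)$.
\end{proof}

\section{The uncoordinated forest has cost $O(\log k\log\log k)\cdot\OPT$}\label{sec:upper}

Let $I'_j$ be the set of requests in $I_j$ that have a short dumbbell, and fix one dumbbell for each of them. We map every dumbbell to a pair of centers, show that there are at most twice as many dumbbells as centers, and charge the centers to the optimal forest.

\subsection{Discrete centers with varying radii}

Fix an optimal forest. For a set $S$ of points, let $\mu(S)$ be the length of the part of this forest that lies in $S$. The total mass of $\mu$ is $\OPT$. Write $m(x,r)=\mu(B_r(x))$.

\begin{lemma}[Packing]\label{lem:mass}
If $x\in X$ and $0\le r\le D$, then $m(x,r)\ge r$.
\end{lemma}
\begin{proof}
The point $x$ is a terminal of some request $i\in I_j$. The optimal forest contains a simple path from $x$ to the other terminal, of length at least $d(s_i,t_i)\ge c_i>D$. The initial part of this path, of length $r$, lies in $B_r(x)$.
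\end{proof}

We compare the mass at an outer radius $R$ with an inner radius $r_0$:
\[
r_0=\frac{D}{256\ell},\qquad R=256\ell^2D.
\]
For $x\in X$, define its \emph{growth} $\lambda(x)$ and its \emph{radius} $r(x)$ by
\[
\lambda(x)=\log\frac{m(x,R)}{r_0},\qquad r(x)=\frac{D}{32\lambda(x)}.
\]
Lemma~\ref{lem:mass} gives $m(x,R)\ge D$. On the other hand, $m(x,R)\le\OPT\le2^\ell D$, and $\ell+\log(256\ell)\le8\ell$ for $\ell\ge2$. Hence
\begin{equation}\label{eq:range}
8\le\lambda(x)\le8\ell,\qquad r_0\le r(x)\le D/256=\ell r_0.
\end{equation}

Scan the points of $X$ in order of non-increasing radius. If the current point $x$ is within distance $2r(v)$ of a center $v$ chosen earlier, assign it to one such center. Otherwise make $x$ a \emph{center} and assign it to itself. Let $N$ be the set of centers. The following is immediate.

\begin{lemma}\label{lem:centers}
The balls $B_{r(v)}(v)$, for $v\in N$, are pairwise disjoint. Every point assigned to $v$ is within distance $2r(v)$ of $v$.
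\end{lemma}

\subsection{The number of dumbbells is linear in the number of centers}

\begin{theorem}\label{thm:count}
$|I'_j|\le2|N|$.
\end{theorem}
\begin{proof}
Form a multigraph on $N$ with one edge for each request in $I'_j$. This edge joins the centers to which the two ends of its dumbbell are assigned. Loops are allowed and contribute two to the degree.

Suppose that there are more than $2|N|$ edges. Repeatedly deleting vertices of degree at most two leaves a nonempty subgraph $\Gamma$ of minimum degree at least three. Let $v$ be a vertex of $\Gamma$ with the largest radius, and put
\[
r=r(v),\qquad \lambda=\lambda(v),\qquad t=\lceil\lambda\rceil.
\]
By~\eqref{eq:range} we have $t\le2\lambda$ and $t\le8\ell$.

Consider a cycle of $\Gamma$ with $q\ge1$ edges. Two points assigned to the same vertex of $\Gamma$ are at distance at most $4r$. Lemma~\ref{lem:sep} therefore gives $4rq>D/2$, that is,
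\[
q>\frac{D}{8r}=4\lambda\ge2t.
\]
So $\Gamma$ has no cycle with at most $2t$ edges, and the non-backtracking walks of $t$ steps from $v$ end at distinct vertices. There are at least $3\cdot2^{t-1}>2^\lambda$ such walks.

Here we use that the dumbbells are short. Adjacent vertices of $\Gamma$ are at distance at most $L+4r$. If $u$ is the end of one of the walks, then every point of $B_{r(u)}(u)$ is within distance
\[
t(L+4r)+r\le8\ell\,(16\ell D+D/64)+D\le R
\]
of $v$. These balls are disjoint by Lemma~\ref{lem:centers}. Each has mass at least $r_0$, by Lemma~\ref{lem:mass} and~\eqref{eq:range}. Thus $m(v,R)>2^\lambda r_0$, which contradicts the definition of $\lambda$.
\end{proof}

\subsection{Charging the centers of all classes}

We need a measure of growth that does not depend on the class. Put
\[
\rho=\frac{\OPT}{256\ell\cdot2^\ell},\qquad b=18+\lceil3\log\ell\rceil.
\]
For every point $y$ and every integer $a$, define
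\[
\psi_a(y)=\log\max\Bigl\{\rho,\ m\Bigl(y,\frac{\OPT}{512\ell\cdot2^{a}}\Bigr)\Bigr\},
\qquad
\phi_a(y)=\psi_{a-b}(y)-\psi_a(y).
\]
The sequence $\psi_a(y)$ is non-increasing in $a$, so $\phi_a(y)\ge0$. Its values lie in the interval $[\log\rho,\log\OPT]$, whose length is at most $8\ell$. The sum of the $\phi_a(y)$ over one residue class modulo $b$ telescopes, and is thus at most $8\ell$. Consequently
\begin{equation}\label{eq:telescope}
\sum_{a=1}^{\ell}\phi_a(y)\le8\ell b\qquad\text{for every } y.
\end{equation}

\begin{lemma}\label{lem:charge}
$\displaystyle\sum_{i\in I'_j}c_i\le256\int\phi_j\,d\mu+128\,(1+\log\ell)\,\OPT$.
\end{lemma}
\begin{proof}
Each request in $I'_j$ pays at most $2D$, and $D=32\lambda(v)r(v)$ for every $v\in N$. By Theorem~\ref{thm:count},
\begin{equation}\label{eq:pay}
\sum_{i\in I'_j}c_i\le4D|N|=128\sum_{v\in N}\lambda(v)r(v).
\end{equation}
Fix $v\in N$, and write $r=r(v)$ and $M_v=m(v,r)\ge r$. Split the growth of $v$ as
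\[
\lambda(v)=\log\frac{m(v,R)}{M_v}+\log\frac{M_v}{r}+\log\frac{r}{r_0}.
\]
For the last two terms we have $r\log(M_v/r)\le M_v$ and, by~\eqref{eq:range}, $r\log(r/r_0)\le M_v\log\ell$.

For the first term, take any $y\in B_{r/2}(v)$. The radius in the definition of $\psi_j$ is $r_0/2$. Since $B_{r_0/2}(y)\subseteq B_r(v)$ and $\rho\le r_0\le M_v$, we get $\psi_j(y)\le\log M_v$. The radius in the definition of $\psi_{j-b}$ is $2^br_0/2\ge2^{17}\ell^3r_0=2R$. Since $B_{2R}(y)\supseteq B_R(v)$, we get $\psi_{j-b}(y)\ge\log m(v,R)$. So the first term, which is nonnegative, is at most $\phi_j(y)$ throughout $B_{r/2}(v)$. This ball has mass at least $r/2$ by Lemma~\ref{lem:mass}. Altogether,
\[
\lambda(v)r(v)\le2\int_{B_{r/2}(v)}\phi_j\,d\mu+(1+\log\ell)\,M_v.
\]
The balls $B_{r(v)}(v)$ are disjoint and $\phi_j\ge0$. Summing over $v\in N$ and using~\eqref{eq:pay} proves the lemma.
\end{proof}

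\begin{theorem}\label{thm:upper}
On every instance with $k\ge4$ requests, $\ALG=O(\log k\log\log k)\cdot\OPT$.
\end{theorem}
\begin{proof}
The requests in no class pay at most $\OPT$. By Theorem~\ref{thm:dumbbells}, the requests in the $\ell$ sets $I_j\setminus I'_j$ pay at most $\ALG/2$ in total. We bound the remaining requests by summing Lemma~\ref{lem:charge} over $j$ and applying~\eqref{eq:telescope}. This gives
\[
\ALG\le\OPT+\frac{\ALG}{2}+2048\,\ell b\cdot\OPT+128\,\ell(1+\log\ell)\,\OPT.
\]
As $b=O(\log\ell)$, we conclude that $\ALG=O(\ell\log\ell)\cdot\OPT$.
\end{proof}

\section{The bound on the uncoordinated forest is tight}\label{sec:lower}

The hard instance consists of a \emph{base path} on the vertices $1,\dots,n$, with edges of length one, and some additional edges called \emph{chords}. Each vertex is an end of at most one chord. The requests will be the chords, and the greedy algorithm will buy all of them, although the base path alone is a feasible solution.

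Chords of a finer scale are short and numerous, so they could serve as shortcuts for requests of a coarser scale. The next lemma shows that a small number of fine chords does not take a path to many more vertices.

\begin{lemma}\label{lem:reach}
Let $g\ge1$ and $h,p\ge0$ be integers, and put $S=2p+2$. Call a chord \emph{coarse} if both of its ends are multiples of $2^h$, and \emph{fine} otherwise. From any vertex, the simple paths that use at most $2^hg$ base edges and at most $p$ fine chords reach at most
\[
5^{2g+2S}\,(2^{h+1}g+1)^S
\]
vertices.
\end{lemma}
\begin{proof}
Removing the chords from such a path leaves a sequence of \emph{runs} along the base path. The first and last runs may be empty. Each run moves in one direction. Since a vertex has at most one chord, the signed lengths of the runs determine the path.

Call a run \emph{regular} if it is preceded and followed by coarse chords. Its length is $a2^h$ for an integer $a\ge1$, and the values $a$ of all regular runs sum to at most $g$. Every other run is first, last, or next to a fine chord, so there are at most $S$ other runs.

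Encode a regular run by $a$ copies of the symbol $+$ or $-$, according to its direction. Encode any other run by the symbol $*$, and put a separator between consecutive runs. The resulting word has at most $g$ signs, $S$ stars and $g+S$ separators. There are at most $5^{2g+2S}$ words of length at most $2g+2S$ over four symbols. To recover the path it remains to specify, for each star, a signed length between $-2^hg$ and $2^hg$.
\end{proof}

\paragraph{The instance.}
Let $J\ge2$ be an integer, and put
\[
g=4^J,\qquad n=2^{13g}.
\]
For $0\le j<J$, the \emph{sites} of level $j$ are the odd multiples of $2^j$. There are $n/2^{j+1}$ of them. A chord of level $j$ joins two sites of level $j$ and has length $2^jg$.

For each $0\le h<J$ we also define an auxiliary \emph{$h$-length}. Base edges have $h$-length one, chords of level at least $h$ have $h$-length zero, and chords of level below $h$ have $h$-length $g$. Two vertices are \emph{close} if, for some $h$, the current graph has a path between them of $h$-length at most $2^hg$. Starting from the base path, we select chords greedily.

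\emph{As long as there are two sites of the same level that have no chord and are not close, choose any such pair and join it by a chord.}

\begin{lemma}\label{lem:instance}
The final graph has the following properties.
\begin{enumerate}
\item For every $0\le h<J$, every cycle has $h$-length greater than $2^hg$.
\item For every $0\le j<J$, there are at least $n/2^{j+3}$ chords of level $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every cycle contains a chord. Consider the chord of the cycle that was added last. The rest of the cycle was present at that moment, and the ends of the chord were not close. This proves the first claim.

A path of $h$-length at most $2^hg$ has at most $2^hg$ base edges and at most $2^h$ chords of level below $h$. Apply Lemma~\ref{lem:reach} with $p=2^h\le\sqrt g/2$. Then $S\le2\sqrt g$ and $2^{h+1}g+1\le g^2$. As $g\ge16$, we have $4\sqrt g\le g$ and $\log g\le\sqrt g$. So the number of vertices reached is at most
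\[
5^{2g+4\sqrt g}\,g^{4\sqrt g}\le5^{3g}\,2^{4g}\le2^{11g}.
\]
Hence each vertex is close to at most $J2^{11g}$ vertices, itself included.

When the selection stops, the sites of level $j$ that have no chord are pairwise close. Their number is therefore at most $J2^{11g}\le n/2^{j+2}$. The remaining sites of level $j$, at least $n/2^{j+2}$ in number, are paired by chords.
\end{proof}

\begin{theorem}\label{thm:lower}
For every sufficiently large $k$ there is an instance with $k$ requests on which $\ALG=\Omega(\log k\log\log k)\cdot\OPT$, however ties are broken.
\end{theorem}
\begin{proof}
Take the largest $J$ for which $n\le k$, and build the graph above. Request the two ends of each chord once, in order of non-increasing level. We claim that each agent buys exactly its own chord.

Suppose that this holds before a chord $e$ of level $j$ is requested. All edges bought so far are chords of level at least $j$. So the current price of every edge is at least its $j$-length. Any simple path between the ends of $e$, other than $e$ itself, forms a cycle with $e$. The $j$-length of $e$ is zero. By Lemma~\ref{lem:instance}, that path has $j$-length, and hence price, greater than $2^jg$. The chord $e$ costs $2^jg$, so it is the unique cheapest path. This proves the claim.

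By Lemma~\ref{lem:instance}, each level costs at least $(n/2^{j+3})\cdot2^jg=ng/8$. The base path serves all requests, so $\OPT<n$ and
\[
\frac{\ALG}{\OPT}\ge\frac{Jg}{8}=\frac{g\log g}{16}.
\]
There are at most $n/2$ requests. Repeating the last one brings their number to $k$ without changing either cost. Finally, the maximality of $J$ gives $\log k<52g$.
\end{proof}

\section{Cost sharing and the reuse of paths}\label{sec:games}

\paragraph{Ordered cost sharing.}
In a network design game, each of $k$ players chooses a path between its two terminals, and a protocol divides the length of every used edge among its users. An \emph{ordered protocol}~\cite{CRV} fixes a ranking $1,\dots,k$ of the players, independently of the instance, and charges each edge entirely to its first user in the ranking. The \emph{price of anarchy} of an instance is the largest total cost of a pure Nash equilibrium, divided by $\OPT$.

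\begin{corollary}\label{cor:game}
In undirected networks with $k$ players, the worst-case price of anarchy of an ordered protocol is $\Theta(\log k\log\log k)$. The lower bound holds even for the cheapest pure equilibrium.
\end{corollary}
\begin{proof}
Player $i$ pays for exactly those edges of its path that players $1,\dots,i-1$ do not use. So a choice of paths is an equilibrium if and only if it is a run of the greedy algorithm in the order of the ranking. Now apply Theorems~\ref{thm:upper} and~\ref{thm:lower}.
\end{proof}

\paragraph{Paths that can be entered only at their ends.}
Lemma~\ref{lem:hubs} uses the fact that a later agent may enter and leave a bought path at intermediate vertices. Consider the variant, also discussed in~\cite{BDM}, in which serving a request only adds a link of length zero between $s_i$ and $t_i$. Each agent pays the current distance between its terminals, and no edge of $G$ becomes free. The requests of one class still satisfy the inequality of Lemma~\ref{lem:sep}. The next theorem shows that this separation alone cannot improve the $O(\log^2k)$ bound of~\cite{AAB}.

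\begin{theorem}\label{thm:variant}
In this variant, the total payment can be $\Omega(\log^2k)\cdot\OPT$, even when $G$ is a path.
\end{theorem}
\begin{proof}
Let $g\ge16$, and let $G$ be the base path on $n=2^{13g}$ vertices. For $j=g-1,\dots,0$ in turn, do the following. As long as two unused odd multiples of $2^j$ are at current distance greater than $2^jg$, request such a pair.

During round $j$, the links of length zero form a matching on multiples of $2^j$. By Lemma~\ref{lem:reach} with $h=j$ and $p=0$, at most $5^{2g+4}(2^gg+1)^2\le2^{11g}$ vertices are within current distance $2^jg$ of any vertex. There are $n/2^{j+1}\ge2^{12g}$ odd multiples of $2^j$, so at least half of them are used. Thus round $j$ has at least $n/2^{j+3}$ requests and costs at least $ng/8$. The total payment is at least $ng^2/8$, while $\OPT<n$ and $k\le n$.
\end{proof}

\section{Conclusion and future work}

The greedy algorithm for online Steiner forest has competitive ratio $\Theta(\log k\log\log k)$. Agents who buy only what they need therefore lose a factor $\Theta(\log\log k)$, in the worst case, against the best online planner. Two questions remain. Our lower bound uses a fixed bad order of the requests, and we do not know the ratio when the order is random. We also do not know whether some other cost-sharing protocol that is independent of the network achieves a price of anarchy of $O(\log k)$.

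\end{document}
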